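\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cA}{\mathscr{A}}
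\newcommand{\cB}{\mathscr{B}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bB}{\overline{B}}
\newcommand{\ot}{\otimes}
\newcommand{\bks}{\backslash}

\title{$p$-adic $L$-functions for the symmetric square of $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n$ over a totally real field, nearly ordinary at $p$. If $n$ is even, assume that the two middle entries of each weight are distinct. We construct a meromorphic cyclotomic $p$-adic $L$-function for the symmetric square of $\pi$. Its interpolation formula has the factors at $p$ and at infinity predicted by Coates and Perrin-Riou.

For $n=2$ such functions go back to Coates, Schmidt and Hida. We allow any $n$ and assume no self-duality. The function is a quotient of $p$-adic families of Flicker and Bump--Friedberg integrals. A second quotient gives $p$-adic Asai $L$-functions in even rank over real quadratic fields.
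\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Coates and Perrin-Riou \cite{CPR, Co} conjectured that the critical $L$-values of the cyclotomic twists of an ordinary motive, modified in a precise way at $p$ and at infinity, are the values of one $p$-adic meromorphic function. We construct this function for
$$L(s,\Sym^2\pi\ot\chi),$$
where $\pi$ is a cohomological cuspidal representation of $\GL_n$ over a totally real field.

For $n=2$ one may use modular forms of half-integral weight. For $n\geq 3$ the corresponding integral \cite{BG} lives on a double cover of $\GL_n$, and it has no known cohomological meaning. We interpolate two other zeta integrals instead, and divide one by the other. The result is Theorem \ref{A}, which is compared with the literature in \S~\ref{previous}.

Two things are left open. The conjecture also predicts that the function is a bounded measure, up to some explicit poles. We do not prove this: we only exclude poles at critical points, for semistable $\pi$. Moreover, for even $n$ we impose a condition on the middle weights, whose only role is to avoid a central $L$-value.

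\subsection{Statement of the main results}
Fix a prime $p$, an isomorphism $\iota\colon\C\to\overline{\Q}_p$, a totally real field $F$ with ad\`ele ring $\A$, and an integer $n\geq2$. Put
$$r=\lfloor n/2\rfloor,\qquad \rho_a=(n+1)/2-a\quad(1\leq a\leq n).$$
Let $\psi$ be the character of $F\bks\A$ with $\psi_v(x)=e^{2\pi ix}$ at the real places. For characters $\nu=(\nu_1,\dots,\nu_n)$ of a local field, $I(\nu)$ denotes normalised induction from the \emph{lower} triangular Borel subgroup $\bB$.

\subsubsection{Ordinary representations}
Let $\pi$ be a regular algebraic cuspidal representation of $\GL_n(\A)$. At a real place $v$, it has the infinitesimal character of the algebraic representation of some highest weight $\mu_{1,v}\geq\dots\geq\mu_{n,v}$. By Clozel's purity lemma \cite{Cl}, the integer $w=\mu_{a,v}+\mu_{n+1-a,v}$ is independent of $a$ and $v$. Put
$$k_\pi=\min_{a,v}\,(\mu_{a,v}-\mu_{a+1,v}).$$
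Through $\iota$, each real place $v$ gives an embedding $\iota_v\colon F\to\overline\Q_p$, and so a place $\wp\mid p$; we write $v\mapsto\wp$. We call $\pi$ \emph{ordinary} if each $\pi_\wp$, $\wp\mid p$, is a subquotient of some $I(\nu_\wp)$ for which the characters
\begin{equation}\label{ord}
x\longmapsto \iota\big(\nu_{a,\wp}(x)|x|^{-\rho_a}\big)\prod_{v\mapsto\wp}\iota_v(x)^{\mu_{a,v}}
\end{equation}
of $F_\wp^\times$ take values in $p$-adic units. This is Hida's near ordinarity; the $\nu_{a,\wp}$ may be ramified. We call $\pi$ \emph{semistable} if it has an Iwahori-fixed vector at every finite place.

\subsubsection{Critical points}
A Hecke character $\chi$ of $F$ has \emph{type} $(k,\epsilon)\in\Z\times\Z/2$ if $\chi_v(x)=x^{-w-k}\sgn(x)^\epsilon$ at every real place. The point $s=0$ is critical for $L(s,\Sym^2\pi\ot\chi)$ and lies to the left of the centre exactly when $\chi$ has type $(k,n)$ with $0\leq k\leq k_\pi$. The functional equation exchanges the remaining critical points with the analogous points for $\pi^\vee$.

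Let $\cG\cong\Z_p$ be the Galois group of the cyclotomic $\Z_p$-extension of $F$, viewed as a quotient of the id\`ele class group. Let $\Lambda=\Z_p[[\cG]]\ot_{\Z_p}\overline\Q_p$ and let $\cK$ be its fraction field. Elements of $\cK$ are meromorphic functions of a character $\kappa\colon\cG\to\overline\Q_p^\times$, and a non-zero element has finitely many zeros and poles.

Let $\theta$ be a finite-order Hecke character of \emph{sign} $\epsilon$, meaning that $\theta_v=\sgn^\epsilon$ for all real $v$. We say that $\kappa$ is \emph{$\theta$-critical} if $\iota\theta\cdot\kappa$ is the $p$-adic avatar
$$\widehat\chi(a)=\iota\big(\chi(a)N_{F/\Q}(a_\infty)^{w+k}\big)\,N_{F/\Q}(a_p)^{-w-k}$$
of a character $\chi$ of type $(k,\epsilon)$ with $0\leq k\leq k_\pi$. Each such $k$ occurs for infinitely many $\kappa$. Whenever a critical $\kappa$ is under discussion, $\chi$ and $k$ have this meaning.

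\subsubsection{Interpolation factors}
Put $k_{ab,v}=\mu_{a,v}+\mu_{b,v}+\rho_a+\rho_b-w-k$. This is a positive integer if $a+b\leq n$ and $k\leq k_\pi$. Define
\begin{equation}\label{calL}
\cL(s,\Sym^2\pi,\chi)=\prod_{\substack{a\leq b\\ a+b\leq n}}
\Bigg(\prod_{v\mid\infty}\frac{\Gamma(k_{ab,v})}{(2\pi i)^{k_{ab,v}}}
\prod_{\wp\mid p}\gamma(s,\nu_{a,\wp}\nu_{b,\wp}\chi_\wp,\psi_\wp)^{-1}\Bigg)\cdot L^{p\infty}(s,\Sym^2\pi\ot\chi).
\end{equation}
Here $\gamma$ is Tate's gamma factor, and $L^{p\infty}$ includes the Euler factors given by the local Langlands correspondence at all places prime to $p\infty$. At $s=0$ this is the modified $L$-value of Coates and Perrin-Riou. We define $\cL(s,\wedge^2\pi,\chi)$ in the same way, with $\wedge^2$ in place of $\Sym^2$ and $a<b$ in place of $a\leq b$.

\subsubsection{Main theorem}
Our condition on the weights is
\begin{equation}\label{mid}
n\text{ is odd, or }\mu_{r,v}>\mu_{r+1,v}\text{ for every real place }v.
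\end{equation}

\begin{theoA}\label{A}
Let $\pi$ be an ordinary regular algebraic cuspidal representation of $\GL_n(\A)$ satisfying \eqref{mid}, and let $\theta$ be a finite-order Hecke character of sign $n$. There is a unique
$$L_p(\Sym^2\pi\ot\theta)\in\cK$$
such that, for all but finitely many $\theta$-critical $\kappa$, both sides of
\begin{equation}\label{interp}
L_p(\Sym^2\pi\ot\theta)(\kappa)=\iota\,\cL(0,\Sym^2\pi,\chi)
\end{equation}
are finite and the equality holds. If $\pi$ is semistable, this is true for every $\theta$-critical $\kappa$.
\end{theoA}

No period appears in \eqref{interp} because $\iota$ is an isomorphism, so that a period would only rescale $L_p$. In particular, no unspecified constant depends on $k$. The prime $p$ may be $2$, and it may ramify in $F$.

\subsubsection{Asai $L$-functions}
Suppose now that $F$ is real quadratic and $p=\wp_1\wp_2$ splits, with real places $v_i\mapsto\wp_i$. Let $l_{a,i}=\mu_{a,v_i}+\rho_a$, and let $\As\,\pi$ denote tensor induction to $\Q$. For a Hecke character $\chi$ of $\Q$ of type $(k,\epsilon)$, put $k_{ab}=l_{a,1}+l_{b,2}-w-k$ and
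$$\cL(s,\As\,\pi,\chi)=\prod_{l_{a,1}+l_{b,2}>w}\frac{\Gamma(k_{ab})}{(2\pi i)^{k_{ab}}}\,\gamma(s,\nu_{a,\wp_1}\nu_{b,\wp_2}\chi_p,\psi_p)^{-1}\cdot L^{p\infty}(s,\As\,\pi\ot\chi).$$

\begin{theoA}\label{B}
Let $n$ be even and let $\pi$ be as in Theorem \ref{A}. Assume that the $2n$ numbers $l_{a,i}$ are distinct, and let $k'+1$ be the least distance between two of them. For every Dirichlet character $\theta$ there is a unique $L_p(\As\,\pi\ot\theta)\in\cK$ such that
$$L_p(\As\,\pi\ot\theta)(\kappa)=\iota\,\cL(0,\As\,\pi,\chi)$$
for all but finitely many of the $\kappa$ with $\iota\theta\cdot\kappa=\widehat\chi$ and $0\leq k\leq k'$.
\end{theoA}

\subsubsection{Previous related work}\label{previous}
For $n=2$, the $p$-adic symmetric square $L$-function is due to Coates--Schmidt, Schmidt and Hida \cite{CS, Sc, Hi}; see \cite{Ro} for Hilbert modular forms. In that case the poles are much better understood, and \eqref{mid} is not needed. For $n\geq3$ we know of no earlier construction, apart from functorial lifts whose symmetric square can be recognised as another $L$-function. Grobner \cite{Gr} proved a rationality result for the complex $L$-function. For $n=2$, $p$-adic Asai $L$-functions over real quadratic fields were constructed by Grossi--Loeffler--Zerbes \cite{GLZ}. They use the coherent cohomology of Hilbert modular surfaces, which has no counterpart for $n>2$.

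Our numerator generalises the $p$-adic Asai $L$-functions for $\GL_2$ over CM fields of Loeffler--Williams and Namikawa \cite{LW, Na}. Mirabolic Eisenstein classes in higher rank were recently used by Liu \cite{Liu} for $\GL_n\times\GL_n$ over fields containing a CM field. Quotients of $p$-adic $L$-functions occur in \cite{Hi} and, for the symmetric cube of $\GL_2$, in \cite{BR}. The device of gluing quotients over varying auxiliary data, in order to remove poles at classical points, is used in \cite{Di}.

\subsection{Idea of proof and organisation of the paper}
Let $E/F$ be a CM extension with character $\eta$. Then
\begin{equation}\label{factor}
L(s,\As(\pi_E)\ot\chi)=L(s,\Sym^2\pi\ot\chi)\,L(s,\wedge^2\pi\ot\chi\eta).
\end{equation}
The left side is represented by Flicker's integral \cite{Fl}. The last factor, multiplied by a standard $L$-function in an independent variable, is represented by the Bump--Friedberg integral \cite{BF}. Both integrals pair a cuspidal class of lowest degree with a mirabolic Eisenstein class, and we treat them together.

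In \S~\ref{s2} we compare the local integrals with integrals over an open orbit, following the strategy of Li--Liu--Su--Sun \cite{LLSS}. For Bump--Friedberg integrals this comparison is due to Jin--Liu--Sun \cite[Theorem 1.6]{JLS}, and for Flicker integrals it is the subject of \cite{FA}. We give a single proof of both, in the normalisation we need. In \S~\ref{s3} we evaluate the archimedean integrals. We use translation by algebraic representations as in \cite{LLS}, and we show that the cohomological vector is itself a translate of a spherical vector. (Other computations of archimedean Flicker integrals are in \cite{CC, LiS}.) In \S~\ref{s4} we interpolate the global integrals. Open orbits play the same role there as in \cite{Lo, LS}, and the integrality of Eisenstein classes comes from \cite{BKL}. In \S~\ref{s5} we form the quotients and let $E$ vary.

\section{Local zeta integrals}\label{s2}

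In this section $F$ is a local field of characteristic zero. The algebraic constructions make sense over a number field too.

\subsection{Two symmetric pairs}\label{pairs}
We consider two cases.
\begin{itemize}
\item[(A)] $E$ is a quadratic \'etale $F$-algebra, with conjugation $t\mapsto\bar t$.
\item[(B)] $E=F$ and $\bar t=t$.
\end{itemize}
Let $\Nm$ and $\Tr$ be the norm and trace from $E$ to $F$, and let $|t|_E=|\Nm\,t|$. The $F$-group $G=\GL_n(E)$ acts on row vectors on the right. Let $B=TN$ be its upper triangular Borel subgroup. Put
$$\varepsilon=\mathrm{diag}((-1)^{n-1},\dots,-1,1),\qquad \sigma x=\bar x\varepsilon,\qquad g^\sigma=\varepsilon\bar g\varepsilon .$$
Let $H\subset G$ and $V=V^+\subset E^n$ be the fixed points of $\sigma$, and let $N_H=N\cap H$. Put $m=\dim_FV$ and $e=(0,\dots,0,1)\in V$. In case (A), $H=\GL(V)$ and $m=n$. In case (B), $H=\GL(V^+)\times\GL(V^-)$, where the $(-1)$-eigenspace $V^-$ has dimension $r$, and $m=n-r$.

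Let $\chi$ and $\alpha_0$ be characters of $F^\times$. We define a character $\xi$ of $H$ and a character $\alpha$ of $F^\times$.
\begin{itemize}
\item[(A)] We take $\alpha=\alpha_0=\chi$, $\det_1=\det$ and $\xi=\chi\circ\det$.
\item[(B)] Let $(\det_1,\det_2)$ be the determinants on $(V^+,V^-)$ if $n$ is even, and on $(V^-,V^+)$ if $n$ is odd. Put $\xi=\chi(\det_1)\,\alpha_0(\det_2/\det_1)$. Put $\alpha=\alpha_0|\cdot|^{1/2}$ if $n$ is even, and $\alpha=\alpha_0$ if $n$ is odd.
\end{itemize}
For $t\in T\cap H=(F^\times)^n$ one finds
\begin{equation}\label{torus}
\xi\,\delta_B^{1/2}\delta_{B\cap H}^{-1}(t)=
\begin{cases}\chi(\det t)&\text{(A)},\\
\prod_{a\text{ odd}}\alpha(t_a)\prod_{a\text{ even}}(\chi/\alpha)(t_a)&\text{(B)}.\end{cases}
\end{equation}
We write $\xi_{s,s'}$ for the character obtained on replacing $\chi,\alpha_0$ by $\chi|\cdot|^s,\alpha_0|\cdot|^{s'}$. In case (A), $s'=s$.

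For $u\in N$ put $y_l(u)=u_{l,l+1}+\bar u_{l,l+1}$. The generic character $\psi_N(u)=\psi(\sum_l y_l(u))$ is trivial on $N_H$. For a $\psi_N$-Whittaker function $W$ and a Schwartz function $\Phi$ on $V$, the Flicker integral (A) or Bump--Friedberg integral (B) is
$$Z(W\ot\Phi,\xi)=\int_{N_H\bks H}W(h)\Phi(eh)\xi(h)\,dh.$$

\subsection{The open orbit}
Denote the rows of $g\in G$ by $g_1,\dots,g_n$. For $x\in V$, put
\begin{align*}
D_i(g)&=\det(g_1,\dots,g_i,\sigma g_1,\dots,\sigma g_{n-i})&&(0\leq i\leq n),\\
C_i(g,x)&=\det(g_1,\dots,g_i,\sigma g_1,\dots,\sigma g_{n-1-i},x)&&(0\leq i<n).
\end{align*}
In case (B), let $P_\pm(g)$ be the determinant of the projections to $V^\pm$ of the first $\dim V^\pm$ rows. These functions transform by evident characters under $(g,x)\mapsto(\beta gh,xh)$, for $\beta\in\bB$ and $h\in H$. For instance, $D_i/C_{i-1}$ is multiplied by the diagonal entry $\beta_i$. Let $\cO\subset G\times V$ be the open set where all $C_i$ and $D_i$ are invertible.

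\begin{lemm}\label{orbit}
The group $\bB\times H$ acts simply transitively on $\cO$.
\end{lemm}
\begin{proof}
The coset $\bB g$ is the flag $\mathcal F_i=\langle g_1,\dots,g_i\rangle$. The $D_i$ are invertible exactly when $\mathcal F$ and $\sigma\mathcal F$ are opposite. Then $E^n$ is the sum of the lines $\mathcal F_i\cap\sigma\mathcal F_{n+1-i}$, and $C_{i-1}$ is invertible exactly when the $i$-th component $x_i$ of $x$ generates the $i$-th line. Thus $\bB\bks\cO$ is the set of bases $(x_i)$ with $\sigma x_i=x_{n+1-i}$. The unique linear map between two such bases commutes with $\sigma$.
\end{proof}

We introduce coordinates of the kind studied in \cite{BFZ}. Let $x_l(t)$ be the elementary unipotent matrix with entry $t$ in position $(l,l+1)$. For an array $t=(t_{ab})_{a+b\leq n}$ of elements of $E^\times$ with $t_{ba}=\bar t_{ab}$, put
$$u(t)=\prod_{a>b}x_{a+b-1}(t_{ab})\cdot\prod_{a\leq r}x_{2a-1}(t_{aa}/2).$$
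The first product is taken in increasing order of $b-a$; factors with the same $b-a$ commute. Let $t^\circ_{ab}=1/2$ if $a\ne b$ in case (B), and $t^\circ_{ab}=1$ otherwise. Our base point is $(g_0,e)$, where $g_0=u(t^\circ)$.

Let $\nu_1,\dots,\nu_n$ be characters of $E^\times$. Define characters of $E^\times$ and $F^\times$ respectively by
$$\eta_{ab}(t)=\nu_a(t)\nu_b(\bar t)\chi(\Nm\,t)\quad(a<b),\qquad \eta_{aa}(t)=\nu_a(t)\alpha(t).$$
In the rest of this section, products over $a,b$ are restricted to $a+b\leq n$.

\begin{lemm}\label{coord}
The map $t\mapsto u(t)N_H$ is an open immersion into $N/N_H$, and $(u(t),e)\in\cO$. Write $u=u(t^\circ t)$ and $(u,e)=(\beta g_0h,eh)$. Then
$$y_l(u)=\sum_{\substack{a<b\\a+b=l+1}}\Tr\,t_{ab}+\sum_{2a=l+1}t_{aa},
\qquad
\nu\delta_{\bB}^{1/2}(\beta)\,\xi(h)^{-1}\,du=c\prod_{a\leq b}\eta_{ab}(t_{ab})\,d^\times t_{ab},$$
where $du$ is the invariant measure on $N/N_H$ and $c>0$ is independent of $\nu$ and $\xi$.
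\end{lemm}
\begin{proof}
The formula for $y_l$ is clear. We have $x_l(t)^\sigma=x_l(-\bar t)$. Hence
$$Y:=u(t)\,(u(t)^\sigma)^{-1}=\prod_{a,b}x_{a+b-1}(t_{ab}),$$
in increasing order of $b-a$. For $i+j\leq n$, the minor of $Y$ with rows $1,\dots,i$ and columns $j+1,\dots,j+i$ is
\begin{equation}\label{minor}
\prod_{a\leq i,\ b\leq j}t_{ab}.
\end{equation}
Indeed, by Lindstr\"om's lemma the minor is a sum over families of disjoint paths from $a$ to $a+j$. Suppose that the $b$-th step of the $a$-th path uses $t_{a'b'}$, and put $z_{ab}=b'-a'$. Then $z_{a+1,b}<z_{ab}<z_{a,b+1}$, while $z_{1b}\leq b-1$ and $z_{a1}\geq1-a$. This forces $z_{ab}=b-a$.

By \eqref{minor}, the coset $u(t)N_H$ determines $t$. The dimensions agree, so the map is an open immersion. Multiplying all rows by $(u(t)^\sigma)^{-1}$ shows that $D_i$ and $C_i$, at $(u(t),e)$, are up to sign the minors \eqref{minor} with $j=n-i$ and $j=n-1-i$. So this point lies in $\cO$. Using $D_a/C_{a-1}$ and the determinant, we get
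$$\beta_a=\prod_{b\leq n-a}t_{ab},\qquad \det h=\prod_{a,b}t_{ab}^{-1}.$$
For $a\leq r$, the $a$-th row of $u(t)$ vanishes beyond column $2a$. Its entries in columns $2a-1$ and $2a$ are $t_{a1}\cdots t_{a,a-1}$ and $t_{a1}\cdots t_{aa}/2$. So in case (B), $P_-(u(t))$ is a triangular determinant. It equals $\prod_{b<a\leq r}t_{ab}$ for even $n$, and $2^{-r}\prod_{b\leq a\leq r}t_{ab}$ for odd $n$. Since $P_-$ transforms by $\beta_1\cdots\beta_r\det(h|V^-)$, we obtain in all cases
$$\xi(h)^{-1}=\prod_{a<b}\chi(\Nm\,t_{ab})\prod_{a\leq r}\alpha_0(t_{aa}).$$

As $\delta_{\bB}^{1/2}(\beta)=\prod_a|\beta_a|_E^{-\rho_a}$, it remains to show that $du$ is a multiple of
\begin{equation}\label{measure}
\prod_{a<b}|t_{ab}|_E^{\,n+1-a-b}\,d^\times t_{ab}\ \prod_{a\leq r}|t_{aa}|^{c_a}\,d^\times t_{aa},
\end{equation}
where $c_a=n+1-2a$ in case (A) and $c_a=r+1-a$ in case (B). Let $N'\supset N''$ be the subgroups of $N$ in the lower right blocks of sizes $n-1$ and $n-2$. Moving commuting factors gives
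$$u(t)=u'\,x_1(t_{11}/2)\,u'',\qquad u'=x_{n-1}(t_{n-1,1})\cdots x_2(t_{21}),$$
where $u''\in N''$ is attached to the array $(t_{a+1,b+1})$. The stabiliser of $x_1(t_{11}/2)N_H$ in $N'$ is $N''\cap H$. The quotient $N'/N''$ has as affine coordinates the entries $\pm t_{21}\cdots t_{j1}$, $2\leq j<n$, of the second row of $u'^{-1}$. Induction on $n$ and invariance under $N'$ now give \eqref{measure}, up to a function of $t_{11}$. Finally, conjugation by $\mathrm{diag}(z,1,\dots,1)\in H$ multiplies $t_{11}$ by $z$, fixes the other coordinates, and multiplies $du$ by $|z|^{c_1}$. So that function is constant.
\end{proof}

\subsection{Comparison of integrals}
For $f\in I(\nu)$, let $W_f(g)=\int_Nf(ug)\psi_N(u)^{-1}du$ be the Jacquet integral. It converges if $\mathrm{Re}\,\nu_1<\dots<\mathrm{Re}\,\nu_n$, and it is entire in $\nu$ on flat sections. We write $Z(f\ot\Phi,\xi)$ for $Z(W_f\ot\Phi,\xi)$. By \eqref{torus} and the standard estimates for Whittaker functions \cite[\S\S~2.5--2.7]{BP}, this integral is absolutely convergent and holomorphic in $(\nu,\xi)$ on the domain
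$$\mathscr D\colon\quad \mathrm{Re}\,\chi,\ \mathrm{Re}\,\alpha>C\max_a|\mathrm{Re}\,\nu_a|,$$
for $C$ large. Put
\begin{align*}
J(f\ot\Phi,\xi)&=\int_Hf(g_0h)\Phi(eh)\xi(h)\,dh,\\
\gamma(\nu,\xi)&=\prod_{a<b}\gamma(0,\eta_{ab},\psi\circ\Tr)\prod_{a\leq r}\gamma(0,\eta_{aa},\psi).
\end{align*}

We use $J$ in two situations. If $F$ is non-archimedean, $f\ot\Phi$ will have compact support in $\bB\bks\cO$, so that $J$ is entire. If $F=\R$, the vectors $f$ and $\Phi$ are arbitrary. In that case Lemma \ref{orbit} rewrites $J$ as the integral of $f\ot\Phi$ over $K\times V$, where $K\subset G$ is maximal compact, against a product of characters of the polynomials $C_i$, $D_i$, $P_-$. It converges when the exponents of these characters are large, and it extends meromorphically to all $(\nu,\xi)$ by Bernstein's theorem on complex powers \cite{Be}. The domain of absolute convergence is convex, so the extension agrees with the integral throughout the interior of that domain.

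\begin{prop}\label{compare}
In both situations, we have on $\mathscr D$
$$Z(f\ot\Phi,\xi)=c\,\gamma(\nu,\xi)^{-1}J(f\ot\Phi,\xi),$$
where $c>0$ depends only on the Haar measures.
\end{prop}
\begin{proof}
By analytic continuation, we may assume that $\mathrm{Re}\,\nu_1<\dots<\mathrm{Re}\,\nu_n$ and that all exponents are small. Then every $\eta_{ab}$ has a small positive exponent.

For $z\in(F^\times)^{n-1}$, let $W_f^z$ be the Jacquet integral for the character $\psi(\sum_l z_ly_l(u))$. Choose $t\in T\cap H$ with $t_l/t_{l+1}=z_l$ and $t_n=1$. Then $W_f^z(g)=\nu\delta_B^{1/2}(t)^{-1}W_f(tg)$. So the zeta integral of $W_f^z$ is $\varrho(z)Z$, where $Z=Z(f\ot\Phi,\xi)$ and
$$\varrho(z)=\nu\xi\delta_B^{1/2}\delta_{B\cap H}^{-1}(t)^{-1}.$$
The same holds for the integrals of absolute values. By \eqref{torus}, $\varrho$ has small exponents, so it is locally integrable on $F^{n-1}$.

Let $\Psi(y)=\int\Psi'(z)\psi(-\sum_l z_ly_l)\,dz$ be a Schwartz function on $F^{n-1}$. By Lemma \ref{coord},
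\begin{align*}
Z\int\Psi'(z)\varrho(z)\,dz
&=\int_{N_H\bks H}\int_Nf(uh)\Psi(y(u))\,du\ \Phi(eh)\xi(h)\,dh\\
&=\int_{N/N_H}\Psi(y(u))\int_Hf(uh)\Phi(eh)\xi(h)\,dh\,du\\
&=c\,J(f\ot\Phi,\xi)\int\Psi\big(y(u(t^\circ t))\big)\prod_{a\leq b}\eta_{ab}(t_{ab})\,d^\times t_{ab}.
\end{align*}
For positive data, the last two equalities hold by Tonelli's theorem, and they show that the last two integrals converge. This justifies the computation in general.

Tate's local functional equation says that $\int\psi(-z\,\Tr\,t)\eta(t)d^\times t=\eta(z)^{-1}\gamma(0,\eta,\psi\circ\Tr)^{-1}$, as distributions in $z$. Hence the last integral above equals
$$\gamma(\nu,\xi)^{-1}\int\Psi'(z)\prod_{a\leq b}\eta_{ab}(z_{a+b-1})^{-1}dz.$$
Since $\Psi'$ is arbitrary, we may compare the two sides at $z=(1,\dots,1)$.
\end{proof}

\section{Archimedean integrals}\label{s3}

In this section $F=\R$, and $E=\C$ in case (A). We fix the component of $\pi$ at a real place. Let $\mu$ be its weight, and put $d_a=\mu_a-\mu_{a+1}=d_{n-a}$. The symbol $[a\leq r]$ is $1$ if $a\leq r$ and $0$ otherwise.

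\subsection{Relative invariants}\label{relinv}
We view a dominant $\mu\in\Z^n$ as the character $\prod_a\Nm(\beta_a)^{\mu_a}$ of $\bB$. The regular functions $P$ on $G_\C$ with $P(\beta g)=\mu(\beta)P(g)$ form an irreducible representation $M_\mu$. A \emph{relative invariant of type $(\mu,\lambda)$} is an element $R\in M_\mu\ot\Pol(V)$ with
$$R(gh,xh)=\lambda(h)R(g,x),\qquad R(g_0,e)=1.$$
Multiplication by $R$ maps $I(\nu)\ot\mathcal S(V)$ to $I(\nu\mu)\ot\mathcal S(V)$. We have $J(R\cdot(f\ot\Phi),\xi\lambda^{-1})=J(f\ot\Phi,\xi)$ where both sides converge, hence everywhere. So Proposition \ref{compare} gives
\begin{equation}\label{translate}
Z(R\cdot(f\ot\Phi),\xi\lambda^{-1})=\frac{\gamma(\nu,\xi)}{\gamma(\nu\mu,\xi\lambda^{-1})}\,Z(f\ot\Phi,\xi).
\end{equation}

Let $0\leq k\leq k_\pi$. In case (B), put $j=\min_v\mu_{m,v}$, the minimum being over all real places. We define $R_k$ and $R^\circ$ by rescaling the following functions to have value $1$ at $(g_0,e)$:
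\begin{align*}
\text{(A)}&& R_k&=\Nm(\det g)^{\mu_n}\prod_{0\leq i<n}C_i^k\prod_{0<a<n}D_a^{d_a-k},& R^\circ&=\prod_{0\leq i<n}C_i;\\
\text{(B)}&& R_k&=(\det g)^{\mu_n}P_+^{u_+}P_-^{u_-}\prod_{0\leq i<r}C_i^k\prod_{0<a<r}D_a^{d_a-k},& R^\circ&=P_+^{\,n+1-2m}\prod_{0\leq i<m}C_i.
\end{align*}
Here $(u_+,u_-)=(\mu_r-j,\ j-\mu_{r+1}-k)$ for even $n$, and $(u_+,u_-)=(d_r-k,\ d_r)$ for odd $n$. These exponents are non-negative: for even $n$ we have $j-\mu_{r+1}\geq2j-w\geq k_\pi$. Adding up weights, $R_k$ has type $(\mu,\lambda_k)$ and $R^\circ$ has type $(\mu^\circ,\lambda^\circ)$, where
\begin{align*}
\text{(A)}&&\lambda_k&={\det}^{w+k},&\lambda^\circ&={\det}^n,&\mu^\circ_a&=n-a;\\
\text{(B)}&&\lambda_k&={\det}_1^{w+k}({\det}_2/{\det}_1)^j,&\lambda^\circ&={\det}_1^{n+1}({\det}_2/{\det}_1)^m,&\mu_a^\circ&=n-a+[a\leq r].
\end{align*}
Put $\xi_k=|\lambda^\circ|\,(\lambda^\circ\lambda_k)^{-1}$. In the notation of \S~\ref{pairs}, it is given by
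\begin{equation}\label{inftype}
\text{(A)}\quad\chi=x^{-w-k}\sgn^n;\qquad\qquad\text{(B)}\quad\chi=x^{-w-k}\sgn^{n+1},\quad\alpha_0=x^{-j}\sgn^m.
\end{equation}

\subsection{The cohomological vector}\label{cohvec}
Let $\nu_a^\circ=|\cdot|_E^{\rho_a-\mu_a^\circ}$. Let $f^\circ\in I(\nu^\circ)$ be the spherical vector, and let $\Phi^\circ(x)=e^{-\pi|x|^2}$.

Let $\Pi$ be the chosen real component of $\pi$ in case (B), and its base change to $\C$ in case (A). It is essentially tempered \cite{Cl}. Grouping the characters with indices $a$ and $n+1-a$, one sees that $\Pi$ is the generic constituent of $I(\nu^\circ\mu^\circ\mu)$, up to a twist by $\sgn$ when $n$ is odd in case (B). We remove these signs once and for all by twisting $\pi$ by a global quadratic character. This changes neither $\Sym^2\pi$, nor $\wedge^2\pi$, nor the products $\nu_{a,\wp}\nu_{b,\wp}$.

The exponents of $\nu^\circ\mu^\circ\mu$ decrease, so $\Pi$ is the unique irreducible quotient of $I(\nu^\circ\mu^\circ\mu)$, and $f\mapsto W_f$ factors through it. Let $\Pi^0$ be the corresponding quotient of $I(\nu^\circ\mu^\circ)$. It is tempered, with trivial infinitesimal character. Multiplication of functions gives a map $I(\nu^\circ\mu^\circ)\to M_\mu^\vee\ot\Pi$. Its image lies in the summand with trivial infinitesimal character, which is irreducible by the translation principle. So the map factors through
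$$\jmath\colon\Pi^0\to M_\mu^\vee\ot\Pi$$
(compare \cite[Proposition 2.1]{LLS}).

Write $\mathfrak g=\fk\oplus\fp$ and $\mathfrak h=\fk_H\oplus\fp_H$ for the standard complexified Cartan decompositions, centres included. Put $b_n=\dim\fp_H-m$, and fix a generator $\vol$ of $\wedge^{\rm top}\fp_H$.

Let $U$ be the Mathai--Quillen Thom form \cite{MQ, BCG} of the bundle $V$ over $H^+/K_H^0$, with the metric $|xh|^2$ at $h$. It is closed and $H^+$-invariant, it has Gaussian decay and integral $1$ on the fibres, and it is multiplicative for orthogonal sums. Its pullback $x^*U$ by a constant section is given at $h$ by $U(xh)$, for an element $U\in\wedge^m\fp_H^\vee\ot\mathcal S(V)$. On a line, the Thom form is $e^{-\pi y^2}dy$. Hence, on the space of matrices that are diagonal in an orthonormal basis of $V$, the form $U(x)$ is
\begin{equation}\label{flat}
x_1\cdots x_m\,\Phi^\circ(x)
\end{equation}
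times a volume form.

\begin{lemm}\label{cocycle}
There is a cocycle $\omega^0\in\mathrm{Hom}_{K^0}(\wedge^{b_n}\fp,\Pi^0)$, vanishing on the centre, such that $(\omega^0\wedge U)(\vol)$ is the image of $R^\circ\cdot(f^\circ\ot\Phi^\circ)$ in $\Pi^0\ot\mathcal S(V)$.
\end{lemm}
\begin{proof}
Choose an orthonormal basis $(v_a)$ of $V$, and in case (B) an orthonormal basis $(v'_a)$ of $V^-$. In case (A), identify $G_\C$ with $\GL(V_\C)^2$, so that $H_\C$ is the diagonal. Let $g_*\in G_\C$ represent the pair of opposite flags defined by $(v_a)$. In case (B), let $g_*$ have rows
$$v_1+iv_1',\ \dots,\ v_r+iv'_r,\ (v_{r+1}),\ v_r-iv_r',\ \dots,\ v_1-iv_1',$$
the middle row being present for odd $n$. In both cases, the definitions give
\begin{equation}\label{Rstar}
R^\circ(g_*,x)=c\,x_1\cdots x_m,\qquad c\neq0.
\end{equation}

The stabiliser $\fb$ of the flag is stable under the Cartan involution. The algebra $\fa=\mathfrak h\cap\fb$ consists of the elements that act by a scalar on each $v_a$, and by the same scalar on $v_a'$. It lies in $\fp_H$ and has dimension $m$. Counting dimensions gives $\mathfrak h+\fb=\mathfrak g$. Therefore
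\begin{equation}\label{transv}
\fk=\fk_H+(\fk\cap\fb),\qquad\fp_H/\fa\cong\fp/(\fp\cap\fb).
\end{equation}
Let $\delta\in\wedge^{b_n}\fp^\vee$ be a determinant form on $\fp/(\fp\cap\fb)$, and let $\mathrm{ev}\in M_{\mu^\circ}^\vee$ be evaluation at $g_*$. Both are eigenvectors of the Borel subalgebra $\fk\cap\fb$ of $\fk$. They have the same weight: $(n-1,n-3,\dots,1-n)$ in case (A), and $(n,n-2,\dots,n+2-2r)$ in case (B). Let $\tau^\vee$ be the irreducible representation of $K^0$ with this highest weight, and let $\ell\in\tau^\vee$ be a highest weight vector.

We recall the structure of $\Pi^0$ from \cite{VZ}. As a $(\mathfrak g,K^0)$-module, it is the sum of the modules cohomologically induced from the classes of Borel subalgebras stable under the Cartan involution. There are two classes in case (B) for even $n$, exchanged by $v'_r\mapsto-v_r'$, and one class otherwise. Each summand contains its $\tau$ once. Its other $K^0$-types have highest weights obtained from that of $\tau$ by adding positive roots. Every $K^0$-map $\wedge^{b_n}\fp\to\Pi^0$ is a cocycle.

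It suffices to work in one summand. Let $q$ be the $K^0$-map from $M_{\mu^\circ}$ to this summand given by $P\mapsto Pf^\circ$. The weights of $M_{\mu^\circ}$ are obtained from the highest weight of $\tau$ by subtracting positive roots, and that highest weight has multiplicity one. So the image of $q$ lies in $\tau$, and $\ell\circ q$ is a multiple of $\mathrm{ev}$. Let $\omega_\tau\colon\wedge^{b_n}\fp\to\tau$ be the $K^0$-map with $\ell\circ\omega_\tau=\delta$. It vanishes on the centre, which lies in $\fb$.

The two tensors
$$(\omega_\tau\wedge U)(\vol),\qquad(q\ot\Phi^\circ)(R^\circ)\quad\in\ \tau\ot\mathcal S(V)$$
are invariant under $K_H^0$. By \eqref{transv}, $\ell$ generates $\tau^\vee$ under $\fk_H$, so each tensor is determined by its image under $\ell$. For the first, this image is a non-zero multiple of $U|_\fa$ by \eqref{transv}, hence a non-zero multiple of \eqref{flat}. For the second, it is a multiple of \eqref{flat} by \eqref{Rstar}. So a suitable multiple of $\omega_\tau$ has the required property.
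\end{proof}

\subsection{Evaluation}
Put $\omega=\jmath\circ\omega^0$, a cocycle with values in $M_\mu^\vee\ot\Pi$ that is independent of $k$. Let $T_k\in\Pi\ot\mathcal S(V)$ be the contraction of $(\omega\wedge U)(\vol)$ with $R_k$, where $\Pol(V)$ acts on $\mathcal S(V)$ by multiplication.

\begin{prop}\label{arch}
The function $Z(T_k,(\xi_k)_{s,s'})$ is holomorphic at $s=s'=0$, with value
$$c\prod_{(a,b)}\frac{\Gamma(k_{ab})}{(2\pi i)^{k_{ab}}},$$
where $c\neq0$ is independent of $k$. The product is over all ordered pairs with $a+b\leq n$ in case (A), and over those with $a<b$ in case (B).
\end{prop}
\begin{proof}
By Lemma \ref{cocycle}, $T_k$ is the image of $R_kR^\circ\cdot(f^\circ\ot\Phi^\circ)$. We apply \eqref{translate} with $R=R_kR^\circ$.

For the parameters $(\nu^\circ,|\lambda^\circ|)$, each $\eta_{ab}$ is a power of the normalised absolute value, with exponent $k^\circ_{ab}$, say. In case (A), $k_{ab}^\circ=1$. In case (B), $k^\circ_{ab}=2-[a\leq r]-[b\leq r]$ for $a<b$, and $k_{aa}^\circ=1-[a\leq r]$. Translation by $R$ multiplies $\eta_{ab}$ by $\Nm^{k_{ab}-k^\circ_{ab}}$ for $a<b$. It multiplies $\eta_{aa}$ by $t^{k_{aa}-1}$ in case (A), and by $t^{k'_a}$ in case (B), where
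\begin{equation}\label{kprime}
k_a'=\mu_a-j+r+1-a\geq1\qquad(a\leq r).
\end{equation}

Integration by parts in Tate's integral shows that replacing $|t|^z$ by $|t|^zt^l$ multiplies $\gamma^{-1}$ by $(2\pi i)^{-l}\Gamma(z+l)/\Gamma(z)$. Over $\C$, replacing $|t|_\C^z$ by $|t|_\C^z(t\bar t)^l$ multiplies it by the square of this number. Up to a non-zero constant independent of $k$, our integral is therefore
$$\prod_{(a,b)}\frac{\Gamma(k_{ab}+s)}{(2\pi i)^{k_{ab}}}\cdot\frac{Z(f^\circ\ot\Phi^\circ,|\lambda^\circ|_{s,s'})}{\prod_{(a,b)}\Gamma(k^\circ_{ab}+s)},$$
multiplied in case (B) by $\prod_{a\leq r}\Gamma(k_a'+s')/\Gamma(s')$.

The exponents of $\nu^\circ$ are non-decreasing, so $W_{f^\circ}\neq0$. The spherical zeta integral is the expected $L$-factor, by Humphries--Jo \cite{HJ} in case (A) and by Stade \cite[Theorem 3.3]{St} in case (B). That is, up to a non-vanishing exponential factor, it equals
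$$\text{(A)}\quad\Gamma_\R(s+1)^n\,\Gamma_\C(s+1)^{n(n-1)/2};\qquad\quad
\text{(B)}\quad\prod_{a=1}^n\Gamma_\R(s'+k_{aa}^\circ)\prod_{1\leq a<b\leq n}\Gamma_\R(s+k_{ab}^\circ).$$
The factors with a pole at the origin are those with $a,b\leq r$ in case (B). Each of these simple poles is cancelled by the corresponding factor in the denominator, and the denominator has no other poles.
\end{proof}

\section{Families of global zeta integrals}\label{s4}

We return to the totally real field $F$, and we suppress $\iota$ from the notation. In case (A), let $E/F$ be a CM extension such that $\Pi=\pi_E$ is cuspidal. In case (B), let $\Pi=\pi$. We write $M_\mu$, $R_k$, $\lambda_k$, $T_k$, $\omega$ and $U$ for the products, over the real places, of the objects of \S~\ref{s3}. Let $A=\R_{>0}$ be the group of positive scalars, embedded diagonally at infinity. Put
$$X=H(F_\infty)^+/K_H^0,\qquad X_G=G(F_\infty)^+/K^0A,\qquad n_V=\dim_\Q V.$$

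\subsection{Eisenstein classes}
Let $\Phi=\Phi^p\ot\one_{\mathfrak B}$ be a Schwartz function on $V(\A^\infty)$ of the following shape. The function $\Phi^p$ is integer-valued with integral zero, and $\mathfrak B\subset V\ot\Q_p$ is a coset of a $\Z_p$-lattice with $0\notin\mathfrak B$. For a polynomial $Q$ on $V_\R=V\ot_\Q\R$, put
$$\Theta(\Phi,Q)=\sum_{x\in V}\Phi(x)Q(x)\,x^*U,\qquad\mathrm{Eis}(\Phi,Q)=\int_A\Theta(\Phi,Q).$$
Both $\Phi$ and its Fourier transform vanish at $0$. By Poisson summation, $\Theta$ therefore decays rapidly at both ends of $A$. So $\mathrm{Eis}(\Phi,Q)$ is a closed $(n_V-1)$-form of moderate growth on $X/A$. These are the transgression forms of \cite{BCG}.

\begin{lemm}\label{eis}
Let $\Gamma\subset H(F)^+$ be a torsion-free arithmetic group fixing $\Phi^p$ and $\mathfrak B$. The class of $Q\mapsto\mathrm{Eis}(\Phi,Q)$ in $H^{n_V-1}(\Gamma,\Pol(V_\R)^\vee)$ is obtained, by taking moments, from a class with coefficients in the $\Z_p$-valued measures on $\mathfrak B$.
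\end{lemm}
\begin{proof}
Choose a $\Gamma$-stable lattice $L\subset V$ such that $\Phi^p$ is periodic under $L$ and $\mathfrak B$ is a coset of $L_p$. For $y\in V_\R$, put
$$\mathrm{Eis}_y(Q)=\int_A\ \sum_{x\in V\cap L_p}\Phi^p(x)Q(x)\,(x+y)^*U.$$
Let $D\subset\mathbb T=V_\R/L$ be the finite set of classes $-x$ with $x\in V\cap L_p$ and $\Phi^p(x)\neq0$. By the argument above, $\mathrm{Eis}_y$ is a closed form on $X/A\times V_\R$ away from the preimage of $D$. It is $\Gamma$-equivariant, and $\mathrm{Eis}_{y+l}(Q)=\mathrm{Eis}_y(Q(\cdot-l))$ for $l\in L$. So it defines a $\Gamma$-equivariant class on $\mathbb T-D$, with coefficients in the local system $\Pol(V_\R)^\vee$. Since $U$ has fibre integral $1$, the residue at $y=-x$ is $\Phi^p(x)\delta_x$, up to a universal sign.

For a ring $R$, let $\mathrm{Log}_R$ be the local system on $\mathbb T$ attached to the completion of $R[L]$ at the augmentation ideal. Thus $\mathrm{Log}_\C=\Pol(V_\R)^\vee$, and $\mathrm{Log}_{\Z_p}$ consists of the measures on $L_p$. Beilinson, Kings and Levin \cite{BKL} prove that the residue map is an isomorphism
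$$H^{n_V-1}(\mathbb T-D,\Gamma;\mathrm{Log}_R)\ \cong\ \ker\Big(\bigoplus_{d\in D}(\mathrm{Log}_R)_d\to R\Big)^\Gamma,$$
where the arrow is the total mass. (Our $\Gamma$ preserves the orientation.) The residues $\Phi^p(x)\delta_x$ are integral and $\Gamma$-invariant, and their total mass is zero. Applying the isomorphism for $R=\Z_p$ and for $R=\C$, we see that our class comes from $\mathrm{Log}_{\Z_p}$.

Finally, choose $y_0\in V\cap\mathfrak B$ lying in $L$ at all primes other than $p$. Its image in $\mathbb T$ is fixed by $\Gamma$ and is not in $D$. We have $\mathrm{Eis}_{y_0}(Q(\cdot+y_0))=\mathrm{Eis}(\Phi,Q)$, so the lemma follows by pulling back to $y_0$.
\end{proof}

\subsection{Cuspidal classes}
Let $G_p=G(F\ot\Q_p)$, and let $\nu$ be the character of its diagonal torus with components $\nu_{a,\wp}\circ\Nm$. The representation $\Pi_p$ is the generic subquotient of $I(\nu)$. By \eqref{ord}, the valuation of $\nu_{a,\wp}(p)$ increases strictly with $a$. So at no place do we have $\nu_b=\nu_a|\cdot|_E$ with $a<b$. By the dual of \cite[Theorem 4.11]{BZ}, it follows that $\Pi_p$ is a quotient of $I(\nu)$. For $f\in I(\nu)$ and $P\in M_\mu$, condition \eqref{ord} also shows that the $p$-adic absolute value $|fP|_p$ is a function on the compact set $\bB\bks G_p$.

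The cocycle $\omega$ attaches to $\varphi\in\Pi^\infty$ and $P\in M_\mu$ a closed form $\omega(\varphi,P)$ on $X_G$, equivariantly for $G(F)^+$. Cusp forms decay rapidly, so these forms define compactly supported classes with coefficients in $M_\mu^\vee$. Their cup products with classes of moderate growth are computed by integration \cite{Bo}.

\begin{lemm}\label{cusp}
Let $0\neq f\in I(\nu)$, and let $\varphi=\varphi^p\ot W_f$ be fixed by a neat compact open subgroup $K^pK_p$, with $K_p$ fixing $f$. There are a finite extension $\mathbb L/\Q_p$ and a constant $C$ with the following property. For every $g\in G(\A^\infty)$, the compactly supported class of $\omega(g\varphi,\cdot)$ on $(G(F)^+\cap gK^pK_pg^{-1})\bks X_G$ comes from a class with coefficients in the lattice
$$\big\{\ell\in M_{\mu,\mathbb L}^\vee\ :\ |\ell(P)|_p\leq C\sup|(g_pf)P|_p\ \text{ for all }P\in M_\mu\big\}.$$
\end{lemm}
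\begin{proof}
For a single $g$ this is clear, since the supremum is a norm and the cohomology is finitely generated. The assertion depends only on the class of $g$ in the finite set $G(F)^+\bks G(\A^\infty)/K^pK_p$.
\end{proof}

The same constant $C$ works after multiplying $f$ and $\varphi$ by an element of $\mathbb L^\times$.

\subsection{Test vectors at $p$}\label{atp}
Let $t=\mathrm{diag}(p^{n-1},\dots,p,1)$, let $N_0\subset G_p$ be the group of integral points of $N$, and put $N_l=t^lN_0t^{-l}$. Let $f\in I(\nu)$ be supported on $\bB N_0$ and equal to $1$ on $N_0$. It is fixed by a compact open subgroup $K_p$ containing $N_0$ and a principal congruence subgroup $\bB_0$ of $\bB$. Then $t^lK_pt^{-l}$ contains $\bB_0N_l$.

Let $f_l$ be the multiple of $g_0^{-1}t^lf$ that is supported on $\bB N_lg_0$ and equal to $1$ on $N_lg_0$. Fix a lattice $L_p\subset V\ot\Q_p$, and let $\Phi_l$ be the characteristic function of $\mathfrak B_l=e+p^lL_p$. Put
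$$H_l=\{h\in H(F\ot\Q_p): f_l(g_0h)\Phi_l(eh)\neq0\}.$$
If $h\in H_l$, write $g_0hg_0^{-1}=\beta u$ with $\beta\in\bB$ and $u\in N_l$. By Lemma \ref{orbit}, $\beta$ and $h$ tend to $1$ uniformly as $l\to\infty$. So for large $l$, the element $h$ lies in $g_0^{-1}t^lK_pt^{-l}g_0$ and preserves $L_p$. It therefore fixes $f_l$ and $\Phi_l$. Conversely, an element fixing $f_l$ and $\Phi_l$ lies in $H_l$. Thus $H_l$ is a compact open subgroup. As soon as $\xi$ is trivial on it, Proposition \ref{compare} gives
\begin{equation}\label{Zp}
Z(f_l\ot\Phi_l,\xi)=c\,\vol(H_l)\,\gamma(\nu,\xi)^{-1}.
\end{equation}

\subsection{Interpolation}
In the next statement, a superscript $S$ means that the Euler factors at $S$ are removed. Condition \eqref{mid} is not needed here.

\begin{theo}\label{families}
Let $\pi$ be ordinary, and let $\theta$ be a finite-order Hecke character.
\begin{enumerate}
\item[(A)] Suppose that $\theta$ has sign $n$, and let $\eta$ be the character of $E/F$. There is $\cA\in\cK$, regular at every $\theta$-critical $\kappa$, with
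$$\cA(\kappa)=\cL(s,\Sym^2\pi,\chi)\,\cL(s,\wedge^2\pi,\chi\eta)\big|_{s=0}.$$
\item[(B)] Suppose that $\theta$ has sign $n+1$. Let $\alpha_0$ be a Hecke character with the real components \eqref{inftype}. Let $S$ be a finite set of places prime to $p\infty$, containing all such places that divide $2$ or at which $F$, $\pi$, $\theta$ or $\alpha_0$ ramifies. There is $\cB\in\cK$, regular at every $\theta$-critical $\kappa$, with
$$\cB(\kappa)=\cL^S(s,\wedge^2\pi,\chi)\cdot L^{Sp\infty}(s',\pi\ot\alpha)\prod_{\wp\mid p}\prod_{a\leq r}\gamma(s',\nu_{a,\wp}\alpha_\wp,\psi_\wp)^{-1}\Big|_{s=s'=0}.$$
\end{enumerate}
In both cases, the complex function on the right is holomorphic at the origin.
\end{theo}
\begin{proof}
We use the unfolding of Flicker \cite{Fl} and of Bump and Friedberg \cite{BF}, in which the character $\xi$ plays no role. For factorisable data, and for $\mathrm{Re}\,s$ and $\mathrm{Re}\,s'$ large, it reads
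\begin{equation}\label{unfold}
\int_{H(F)\bks H(\A)}\varphi(h)\sum_{0\neq x\in V}\Phi(xh)\,\xi_{s,s'}(h)\,dh=\prod_vZ(W_v\ot\Phi_v,\xi_{s,s'}).
\end{equation}
For unramified data, the local factor is $L_v(s,\As(\pi_E)\ot\chi)$ in case (A), and $L_v(s,\wedge^2\pi\ot\chi)L_v(s',\pi\ot\alpha)$ in case (B).

\emph{Choice of data.} At $v\nmid p\infty$, the character $\xi_v$ depends on $\kappa$ only through an unramified twist, so we can choose data independently of $\kappa$. In case (A), we take at each bad place a finite sum of tensors whose integral is the local Asai $L$-factor. This is possible by \cite{JPSS} at split places and by \cite{Ma} at the others: the integrals span the fractional ideal generated by the $L$-factor of the Langlands parameter. In case (B), we take at $v\in S$ data whose integral is $1$. For this, let the restriction of $W_v$ to the mirabolic subgroup be supported near $1$ modulo $N$, and let $\Phi_v$ be supported near $e$. By linearity we may treat one tensor at a time, with $\Phi_v$ a characteristic function.

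At one good place $v_0$, with residue cardinality $q$ and standard lattice $L_0$, we take $\Phi_{v_0}=\one_{L_0}-q^m\one_{\varpi L_0}$. Then $\Phi^p$ has integral zero, and the left side of \eqref{unfold} is entire. The local factor at $v_0$ is multiplied by
$$e(\kappa)=1-q^m(\omega_\Pi\xi)(\varpi),$$
where $\omega_\Pi$ is the central character. This defines an element $e\in\Lambda$. At a critical point, $|\omega_\Pi\xi(\varpi)|$ is $q^{nk}$ in case (A) and $q^{rk}$ in case (B). So $e(\kappa)\neq0$.

At $p$ we take $W_{f_l}\ot\Phi_l$, and at infinity we take $T_k$. Let $\mathcal I(\kappa)$ be the value of \eqref{unfold} at the origin, divided by $\vol(H_l)$. By \eqref{Zp}, it is independent of $l$ for $l$ large in terms of $\kappa$. In case (A), for $a<b$ and $\wp\mid p$, the factor $\gamma(s,\eta_{ab},\psi\circ\Tr)$ equals
$$\gamma(s,\nu_{a,\wp}\nu_{b,\wp}\chi_\wp,\psi_\wp)\,\gamma(s,\nu_{a,\wp}\nu_{b,\wp}\chi_\wp\eta_\wp,\psi_\wp)$$
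up to a Langlands constant independent of $\chi$. So by \eqref{factor}, \eqref{Zp} and Proposition \ref{arch}, the right side of the desired formula is holomorphic at the origin, with value $c\,\mathcal I(\kappa)/e(\kappa)$. Here $c\neq0$ is independent of $\kappa$. It remains to show that $\mathcal I$ is interpolated by an element of $\Lambda$.

\emph{Cohomological interpretation.} Let $\varphi\ot\Phi$ be the finite part of our data. Fix a small compact open subgroup $H^p\subset H(\A^{p\infty})\cap K^p$ that fixes $\Phi^p$ and on which $\xi$ is trivial. For $h\in H(\A^\infty)$, put $\Gamma_h=H(F)^+\cap hH^pH_lh^{-1}$. For a $\Gamma_h$-invariant tensor $R=\sum P_i\ot Q_i\in M_\mu\ot\Pol(V_\R)$, put
$$\langle R\rangle_h=\int_{\Gamma_h\bks X}\sum_i\omega(h\varphi,P_i)\wedge\Theta(h\Phi,Q_i).$$
Integrating first over $A$, we see that this is the cup product of the classes in Lemmas \ref{cusp} and \ref{eis}, contracted with $R$ and evaluated on the fundamental class of $\Gamma_h\bks X/A$. We use here that this manifold maps properly to the arithmetic quotient of $X_G$. Lemma \ref{cusp} with $g=hg_0^{-1}t^l$ and Lemma \ref{eis} give
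\begin{equation}\label{bound}
|\langle R\rangle_h|_p\leq C\sup_{G_p\times(V\ot\Q_p)}\big|(h_pf_l\ot h_p\Phi_l)\cdot R\big|_p,
\end{equation}
with $C$ independent of $h$, $l$ and $R$.

The character $\lambda_k$ is a product of powers of norms to $\Q$ of determinants. It is therefore trivial on $\Gamma_h$, and $R_k$ is $\Gamma_h$-invariant. On $H(F_\infty)^+$ we have $\xi=\lambda_k^{-1}$. Let $h$ run over representatives for $H(F)^+\bks H(\A^\infty)/H^pH_l$. The definition of $T_k$ gives, for a suitable fixed normalisation of the measure,
$$\mathcal I(\kappa)=\sum_h\xi(h)\langle R_k\rangle_h=\sum_h\widehat\xi(h)\,\langle h_pR_k\rangle_h.$$
Here $\widehat\xi(h)=\xi(h)\lambda_k(h_p)^{-1}$ is the $p$-adic avatar of $\xi$. It equals $\widehat\xi_1(h)\kappa(\det_1h)$, for a unit-valued character $\widehat\xi_1$ that depends only on $\theta$ and, in case (B), on $\alpha_0$.

\emph{Passage to the limit.} Enlarge $\mathbb L$ so that all the fixed data are defined over it, and put
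$$\mathcal I_l=\sum_h\widehat\xi_1(h)\,\langle h_pR_0\rangle_h\,[{\det}_1h]\ \in\ \mathbb L[\cG].$$
Let $\|\cdot\|_l$ be the supremum norm on $N_lg_0\times\mathfrak B_l$. By \eqref{bound}, the coefficients of $\mathcal I_l$ are bounded by $C\|R_0\|_l$. For critical $\kappa$ and large $l$, it also gives
$$|\mathcal I_l(\kappa)-\mathcal I(\kappa)|_p\leq C\,\|R_0-R_k\|_l.$$
The sets $N_lg_0\times\mathfrak B_l$ shrink to the point $(g_0,e)$, where $R_0=R_k=1$. So the $\mathcal I_l$ are bounded measures, uniformly in $l$, and $\mathcal I_l(\kappa)\to\mathcal I(\kappa)$. By compactness of the Iwasawa algebra over the integers of $\mathbb L$, a subsequence converges. Its limit interpolates $\mathcal I$.
\end{proof}

\section{The $p$-adic $L$-functions}\label{s5}

From now on we assume \eqref{mid}.

\subsection{The denominator}\label{denom}
Let $\theta$ have sign $n$. Choose a finite set of rational primes containing $2$, $p$, and those above which $F$, $\pi$ or $\theta$ ramifies. Let $S_1$ be the set of places of $F$ above them. Let $m$ and $j$ be as in case (B). Choose a Hecke character $\alpha_1$ with real components $x^{-j}\sgn^{m+1}$, and enlarge the set of primes so that $\alpha_1$ is unramified outside $S_1$. After twisting by characters of the cyclotomic $\Z_q$-extensions, for $q$ in this set, we may assume that $\alpha_1$ is as ramified as we like at each place of $S_1$.

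Let $E/F$ be any CM extension that ramifies at some finite place outside $S_1$, and let $\eta$ be its character. Then $\pi\not\cong\pi\ot\eta$, so $\pi_E$ is cuspidal \cite{AC}. Let $S$ be the set of places prime to $p\infty$ that lie in $S_1$ or ramify in $E$. We apply Theorem \ref{families}(B) to $\theta\eta$, to $\alpha_0=\alpha_1\eta$, and to $S$.

\begin{lemm}\label{standard}
The function of $s'$ in Theorem \ref{families}(B) is finite and non-zero at $s'=0$.
\end{lemm}
\begin{proof}
By the choice of $\alpha_0$, its gamma factors are those of ramified characters, and the Euler factors of $\pi\ot\alpha$ at $S$ and above $p$ are trivial. So we must show that the finite part of $L(s',\pi\ot\alpha)$ is finite and non-zero at $0$. Each archimedean factor there is $\prod_{a\leq r}\Gamma_\C(k_a')$, multiplied by $\Gamma_\R(1)$ if $n$ is odd. This is finite by \eqref{kprime}.

In the unitary normalisation, our point is $0$ if $n$ is odd. If $n$ is even it is
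$$\tfrac12\big(1-\min_v(\mu_{r,v}-\mu_{r+1,v})\big),$$
which is at most $0$ by \eqref{mid}. The completed standard $L$-function is entire. By \cite{JS} and the functional equation, it has no zeros of real part at most $0$.
\end{proof}

Dividing by this constant, we obtain $\cB_E\in\cK$ that is regular at every $\theta$-critical $\kappa$, with
$$\cB_E(\kappa)=\cL^S(0,\wedge^2\pi,\chi\eta).$$

\begin{lemm}\label{nonzero}
We have $\cB_E(\kappa)\neq0$ for all but finitely many critical $\kappa$. We also have $\cB_E(\kappa)\neq0$ for any critical $\kappa$ with the following property: for each $v$ in $S$ or above $p$, the representation $\pi_v$ is a subquotient of some $I(\nu_v)$ with all $\nu_{a,v}\nu_{b,v}\chi_v\eta_v$ ramified.
\end{lemm}
\begin{proof}
Let $\Sigma$ consist of $S$ and the places above $p\infty$. Shahidi's functional equation \cite{Sh90, Sh97} is
$$L^\Sigma(s,\wedge^2\pi\ot\chi\eta)=\prod_{v\in\Sigma}\gamma_v(s)\cdot L^\Sigma(1-s,\wedge^2\pi^\vee\ot\chi^{-1}\eta).$$
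At $s=0$, the last factor is a value at $1+k$ in the unitary normalisation. It does not vanish: for $k=0$ by \cite{Sh97}, and for $k\geq1$ because the Euler product converges absolutely by the bounds of \cite{LRS}.

At a real place, $\gamma_v$ is the Artin factor. The two-dimensional summands of the parameter contribute $\Gamma_\C(k_{ab})$ to the $L$-factor at $0$, and $\Gamma_\C(k_{ab}+2k+1)$ to the dual $L$-factor at $1$, with $a<b$ and $a+b\leq n$. The one-dimensional summands are all $x^{-k}\sgn$, and they contribute values of $\Gamma_\R$ at odd integers. So $\gamma_v(0)$ is finite and non-zero.

If $\pi_v$ is a subquotient of $I(\nu_v)$, then $\gamma_v(s)=\prod_{a<b}\gamma(s,\nu_{a,v}\nu_{b,v}\chi_v\eta_v,\psi_v)$ by multiplicativity. The gamma factor of a ramified character has no zeros or poles. This proves the second assertion.

For the first, note that the characters at $p$ are ramified for all but finitely many critical $\kappa$. At $v\in S$, the factor $\gamma_v(0)$ is a non-zero rational function of $\kappa(\varpi_v)$. Since $\varpi_v$ has infinite order in $\cG$, this function has a zero or pole at only finitely many $\kappa$.
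\end{proof}

For $v\in S$, the inverse Euler factor $L_v(0,\wedge^2\pi\ot\chi\eta)^{-1}$ is a polynomial in $\kappa(\varpi_v)$ with constant term $1$. It defines a non-zero element $e_v\in\Lambda$. Put
$$L_p(\wedge^2\pi\ot\theta\eta)=\cB_E\prod_{v\in S}e_v^{-1}.$$

\begin{coro}\label{ext}
For every finite-order character $\theta'$ of sign $n+1$, there is a non-zero element $L_p(\wedge^2\pi\ot\theta')\in\cK$ whose value is $\cL(0,\wedge^2\pi,\chi)$ at all but finitely many $\theta'$-critical points.
\end{coro}
\begin{proof}
For $\theta'=\theta\eta$ this is the function just defined. The cuspidality of $\pi_E$ has not yet been used, so the construction applies to any CM character $\eta$, with $\theta=\theta'\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
For $E$ as in \S~\ref{denom}, let $\cA_E$ be given by Theorem \ref{families}(A). Define
$$L_{p,E}=\frac{\cA_E}{L_p(\wedge^2\pi\ot\theta\eta)}\ \in\ \cK.$$
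At every critical $\kappa$ where $\cB_E$ and the $e_v$ are non-zero, $\cL(s,\wedge^2\pi,\chi\eta)$ is finite and non-zero at $s=0$. Hence $L_{p,E}$ is regular at $\kappa$ and satisfies \eqref{interp}. By Lemma \ref{nonzero}, this covers all but finitely many critical points. An element of $\cK$ is determined by infinitely many of its values. So we have existence and uniqueness, and
$$L_p(\Sym^2\pi\ot\theta):=L_{p,E}$$
does not depend on $E$.

Now let $\pi$ be semistable. Then each finite component $\pi_v$ is a subquotient of some $I(\nu_v)$ with all $\nu_{a,v}\nu_{b,v}$ unramified. This remains true after the quadratic twist made in \S~\ref{cohvec}. Fix any critical $\kappa$. By weak approximation, choose $E$ as in \S~\ref{denom} such that a place $v\in S_1$ splits in $E$ if $\chi_v$ is ramified, and ramifies in $E$ otherwise. Then $\chi_v\eta_v$ is ramified for all $v$ in $S$ or above $p$. So $e_v=1$ for $v\in S$, and $\cB_E(\kappa)\neq0$ by Lemma \ref{nonzero}. Thus \eqref{interp} holds at $\kappa$. \qed

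\subsection{Proof of Theorem \ref{B}}
Twisting $\pi$ by a finite-order character with opposite signs at $v_1$ and $v_2$ twists $\As\,\pi$ by an odd Dirichlet character. So we may assume that $\theta$ is odd. Since $p$ splits in $F$, the groups $\cG$ for $F$ and for $\Q$ are identified by the norm.

Let $\pi'$ be the automorphic induction of $\pi$ to $\GL_{2n}$ over $\Q$ \cite{AC}. It is cuspidal, because the weights of $\pi$ at the two real places differ. Its infinitesimal character consists of the $2n$ distinct elements $l_{a,i}\in\frac12+\Z$. So $\pi'$ is regular algebraic, with the same $w$ and with $k_{\pi'}=k'\leq k_\pi$. The distance between its two middle parameters is $\min_i(l_{r,i}-l_{r+1,i})\geq2$, so it satisfies \eqref{mid}.

Condition \eqref{ord} for $\pi$ says that $\iota\nu_{a,\wp_i}(p)$ has valuation $-l_{a,i}$. Hence $\pi'$ is ordinary, with the characters $\nu_{a,\wp_i}$ listed in decreasing order of $l_{a,i}$. In this order, two indices have sum at most $2n$ exactly when the corresponding parameters have sum greater than $w$.

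Let $\eta_F$ be the character of $F/\Q$. It is trivial at $p$ and at infinity. On Langlands parameters we have
$$\wedge^2\pi'=\mathrm{Ind}_F^\Q(\wedge^2\pi)\oplus(\As\,\pi\ot\eta_F).$$
Splitting the product in the definition of $\cL$ accordingly gives
$$\cL(s,\wedge^2\pi',\chi\eta_F)=\cL(s,\wedge^2\pi,\chi\circ N_{F/\Q})\,\cL(s,\As\,\pi,\chi).$$
By Corollary \ref{ext}, applied over $\Q$ and over $F$, the function
$$L_p(\As\,\pi\ot\theta)=\frac{L_p(\wedge^2\pi'\ot\theta\eta_F)}{L_p(\wedge^2\pi\ot(\theta\circ N_{F/\Q}))}$$
has the required property. Uniqueness follows as before. \qed

\begin{thebibliography}{LLSS}

\bibitem[AC]{AC} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, 1989.

\bibitem[BR]{BR} D. Banerjee and A. Raghuram, \emph{$p$-adic $L$-functions for $\GL(n)$}, arXiv:1503.01283.

\bibitem[BKL]{BKL} A. Beilinson, G. Kings and A. Levin, \emph{Topological polylogarithms and $p$-adic interpolation of $L$-values of totally real fields}, Math. Ann. 371 (2018), 1449--1495.

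\bibitem[BFZ]{BFZ} A. Berenstein, S. Fomin and A. Zelevinsky, \emph{Parametrizations of canonical bases and totally positive matrices}, Adv. Math. 122 (1996).

\bibitem[BCG]{BCG} N. Bergeron, P. Charollois and L. Garc\'ia, \emph{Transgressions of the Euler class and Eisenstein cohomology of $\GL_N(\Z)$}, Jpn. J. Math. 15 (2020), 311--379.

\bibitem[Be]{Be} I. N. Bernstein, \emph{The analytic continuation of generalized functions with respect to a parameter}, Funct. Anal. Appl. 6 (1972).

\bibitem[BZ]{BZ} I. N. Bernstein and A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977).

\bibitem[BP]{BP} R. Beuzart-Plessis, \emph{Archimedean theory and $\epsilon$-factors for the Asai Rankin--Selberg integrals}, in: Relative trace formulas, Springer, 2021.

\bibitem[Bo]{Bo} A. Borel, \emph{Stable real cohomology of arithmetic groups II}, in: Manifolds and Lie groups, Progr. Math. 14, 1981.

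\bibitem[BF]{BF} D. Bump and S. Friedberg, \emph{The exterior square automorphic $L$-functions on $\GL(n)$}, Israel Math. Conf. Proc. 3 (1990), 47--65.

\bibitem[BG]{BG} D. Bump and D. Ginzburg, \emph{Symmetric square $L$-functions on $\GL(r)$}, Ann. of Math. 136 (1992).

\bibitem[CC]{CC} S.-Y. Chen and Y. Cheng, \emph{Whittaker functions on $\GL_n$ via theta lifting}, arXiv:2602.06315.

\bibitem[Cl]{Cl} L. Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in: Automorphic forms, Shimura varieties, and $L$-functions I, 1990.

\bibitem[Co]{Co} J. Coates, \emph{On $p$-adic $L$-functions attached to motives over $\Q$, II}, Bol. Soc. Brasil. Mat. 20 (1989).

\bibitem[CPR]{CPR} J. Coates and B. Perrin-Riou, \emph{On $p$-adic $L$-functions attached to motives over $\Q$}, Adv. Stud. Pure Math. 17 (1989), 23--54.

\bibitem[CS]{CS} J. Coates and C.-G. Schmidt, \emph{Iwasawa theory for the symmetric square of an elliptic curve}, J. Reine Angew. Math. 375/376 (1987).

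\bibitem[Di]{Di} D. Disegni, \emph{$p$-adic $L$-functions via local-global interpolation: the case of $\GL_2\times\mathrm{GU}(1)$}, Canad. J. Math. 75 (2023).

\bibitem[FA]{FA} \emph{On the Flicker--Asai periods for principal series representations}, preprint, arXiv:2612.19897.

\bibitem[Fl]{Fl} Y. Flicker, \emph{Twisted tensors and Euler products}, Bull. Soc. Math. France 116 (1988).

\bibitem[Gr]{Gr} H. Grobner, \emph{A rationality result for the exterior and the symmetric square $L$-function}, arXiv:1412.8082.

\bibitem[GLZ]{GLZ} G. Grossi, D. Loeffler and S. L. Zerbes, \emph{$p$-adic Asai $L$-functions for quadratic Hilbert eigenforms}, preprint, 2023.

\bibitem[Hi]{Hi} H. Hida, \emph{$p$-adic $L$-functions for base change lifts of $\GL_2$ to $\GL_3$}, in: Automorphic forms, Shimura varieties, and $L$-functions II, 1990.

\bibitem[HJ]{HJ} P. Humphries and Y. Jo, \emph{Test vectors for archimedean period integrals}, arXiv:2112.06860.

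\bibitem[JPSS]{JPSS} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).

\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{A non-vanishing theorem for zeta functions of $\GL_n$}, Invent. Math. 38 (1976).

\bibitem[JLS]{JLS} Y. Jin, D. Liu and B. Sun, \emph{On local Bump--Friedberg integrals}, arXiv:2612.07014.

\bibitem[LLSS]{LLSS} J.-S. Li, D. Liu, F. Su and B. Sun, \emph{Rankin--Selberg convolutions for $\GL(n)\times\GL(n)$ and $\GL(n)\times\GL(n-1)$ for principal series representations}, Sci. China Math. 66 (2023).

\bibitem[LLS]{LLS} J.-S. Li, D. Liu and B. Sun, \emph{Period relations for Rankin--Selberg convolutions for $\GL(n)\times\GL(n-1)$}, Compos. Math. 160 (2024).

\bibitem[LiS]{LiS} B. Lin and D. She, \emph{Archimedean Asai zeta integrals and cohomological test vectors}, arXiv:2610.38191.

\bibitem[Liu]{Liu} D. Liu, \emph{Eisenstein--Kronecker classes and $p$-adic Rankin--Selberg $L$-functions}, arXiv:2612.50575.

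\bibitem[LS]{LS} D. Liu and B. Sun, \emph{Relative completed cohomologies and modular symbols}, arXiv:1709.05762.

\bibitem[Lo]{Lo} D. Loeffler, \emph{Spherical varieties and norm relations in Iwasawa theory}, J. Th\'eor. Nombres Bordeaux 33 (2021).

\bibitem[LW]{LW} D. Loeffler and C. Williams, \emph{$p$-adic Asai $L$-functions of Bianchi modular forms}, Algebra Number Theory 14 (2020).

\bibitem[LRS]{LRS} W. Luo, Z. Rudnick and P. Sarnak, \emph{On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. 66.2 (1999).

\bibitem[MQ]{MQ} V. Mathai and D. Quillen, \emph{Superconnections, Thom classes, and equivariant differential forms}, Topology 25 (1986).

\bibitem[Ma]{Ma} N. Matringe, \emph{Distinguished generic representations of $\GL(n)$ over $p$-adic fields}, Int. Math. Res. Not. (2011).

\bibitem[Na]{Na} K. Namikawa, \emph{A construction of $p$-adic Asai $L$-functions for $\GL_2$ over CM fields}, arXiv:1912.07251.

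\bibitem[Ro]{Ro} G. Rosso, \emph{Derivative at $s=1$ of the $p$-adic $L$-function of the symmetric square of a Hilbert modular form}, arXiv:1306.4935.

\bibitem[Sc]{Sc} C.-G. Schmidt, \emph{$p$-adic measures attached to automorphic representations of $\GL(3)$}, Invent. Math. 92 (1988).

\bibitem[Sh1]{Sh90} F. Shahidi, \emph{A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. 132 (1990).

\bibitem[Sh2]{Sh97} F. Shahidi, \emph{On non-vanishing of twisted symmetric and exterior square $L$-functions for $\GL(n)$}, Pacific J. Math. 181 (1997), 311--322.

\bibitem[St]{St} E. Stade, \emph{Mellin transforms of $\GL(n,\R)$ Whittaker functions}, Amer. J. Math. 123 (2001).

\bibitem[VZ]{VZ} D. Vogan and G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984).

\end{thebibliography}

\end{document}
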